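\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\title{\bfseries Envy-Free Cake Cutting for Monotone Valuations:\\
Logarithmically Many Queries, Boundedly Many Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Dividing a cake into connected pieces with envy at most $\eps$ is hard.
Mackenzie and Suzuki recently proved that seven agents already require
$(1/\eps)^{\Omega(1)}$ queries, and that the problem is PPAD-complete for
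thirteen. Does the difficulty survive a bounded number of extra cuts? For
additive valuations it does not, by the theorem of Aziz and Mackenzie. For
unrestricted preferences it does, by a theorem of Gao, Roghani, Rubinstein
and Saberi.

We settle the intermediate case of monotone valuations, which allow arbitrary
substitutes and complements. For every number $n$ of agents with monotone
Lipschitz valuations, a deterministic protocol divides the whole cake with
envy at most $\eps$ using $O_n(\log(1/\eps))$ value queries. The allocation
has $O(n^2\log n)$ cuts, however small $\eps$ is. The logarithmic dependence
on $\eps$ is optimal. For every fixed $n$, the protocol runs in polynomial
time when the valuations are given by evaluation procedures.
\end{abstract}

\section{Introduction}

Cake cutting asks how to share a divisible resource, modelled by $[0,1]$,
among agents who value it differently. A division is \emph{$\eps$-envy-free}
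if nobody values another share more than $\eps$ above her own. A division
should also be usable: a thousand scattered seconds on a machine are a poor
substitute for a few long sessions. We therefore care both about the number
of queries that a protocol asks and about the number of cuts in its output.

The fewest cuts we can hope for is $n-1$, which gives each of the $n$ agents
one interval. Envy-free divisions of this form exist under very weak
assumptions~\cite{Stromquist,Su}. Much of the algorithmic work on them
concerns \emph{monotone} valuations, for which extra cake never hurts. This
class covers an agent who needs two particular periods together, or who has
no use for more than an hour in total. A protocol is regarded as efficient
if its query bound is polynomial in $\log(1/\eps)$.

Efficient connected protocols are known for three~\cite{DQS}, four~\cite{HR}
and five monotone agents~\cite{MS,FHLT}. Mackenzie and Suzuki~\cite{MS}
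showed that this sequence ends. From seven agents onwards,
$\Omega(\eps^{-1/3})$ queries are necessary, even for additive valuations
with bounded densities. To serve larger populations efficiently, we must
give up connectivity. The natural concession is to allow a number of cuts
that depends on $n$, but not on the precision.

The effect of this concession is understood at two extremes. For additive
valuations, the protocol of Aziz and Mackenzie~\cite{AM} finds an exactly
envy-free division with boundedly many queries and cuts. For preferences
that may depend on the entire division, the problem remains PPAD-hard with
any constant number of pieces~\cite{GRRS}. This leaves the following
question.
\begin{quote}
\emph{Can any fixed number of agents with monotone valuations divide a cake
efficiently, using a number of cuts that does not depend on $\eps$?}
\end{quote}
We show that they can. Up to a factor depending on $n$, they need no more
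queries than the binary search with which two agents halve a cake.

\subsection{Our Results}

\paragraph{Query complexity.}
For $n$ agents with monotone $L$-Lipschitz valuations, we find a complete
$\eps$-envy-free allocation with $O(n^2\log n)$ cuts using
$n^{O(n)}\log(2L/\eps)$ value queries (Theorem~\ref{thm:main}). Each queried
piece also consists of $O(n^2\log n)$ intervals. Every deterministic protocol
whose queries and output involve boundedly many intervals needs
logarithmically many queries (Theorem~\ref{thm:lower}).
Table~\ref{tab:results} places these bounds among the earlier results.

\begin{table}[ht]
\centering\small
\caption{Complete $\eps$-envy-free division for a fixed number $n\ge7$ of
agents. Our result is in bold. The additive row counts Robertson--Webb
queries and the monotone row counts value queries.}
\label{tab:results}
\medskip
\begin{tabular}{@{}lll@{}}
\toprule
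Preferences & Connected pieces & Boundedly many cuts\\
\midrule
Additive & $\Omega(\eps^{-1/3})$ queries~\cite{MS}
 & $O(1)$ queries, exact~\cite{AM}\\
Monotone, Lipschitz & $\Omega(\eps^{-1/3})$ queries~\cite{MS}
 & $\boldsymbol{\Theta(\log(1/\eps))}$ \textbf{queries}\\
Unrestricted & PPAD-hard~\cite{DQS} & PPAD-hard~\cite{GRRS}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Computational complexity.}
When valuations are given by polynomial-time evaluation procedures, the
connected problem is UEOPL-hard from seven agents and PPAD-complete from
thirteen~\cite{MS}. With $O(n^2\log n)$ cuts, we solve it in polynomial time
for every fixed $n$ (Theorem~\ref{thm:time}).

\begin{theorem}[Informal]
Fix any number $n\ge2$ of agents with monotone Lipschitz valuations. An
$\eps$-envy-free division of the whole cake with $O(n^2\log n)$ cuts can be
found with $O(\log(1/\eps))$ queries and in polynomial time. The order of the
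query bound cannot be improved.
\end{theorem}

The search underlying the protocol also reduces the bound for three monotone
agents with \emph{connected} pieces from $O(\log^2(1/\eps))$~\cite{DQS} to
the optimal $O(\log(1/\eps))$ value queries (Proposition~\ref{prop:three}).

Our bounds are tight only in $\eps$. The query bound has a factor $n^{O(n)}$,
and we do not know whether it can be made polynomial. Nor do we know whether
$O(n)$ cuts suffice for monotone valuations.

\medskip
\noindent\textbf{Organisation.}
Section~\ref{sec:model} defines the model and passes to a grid.
Section~\ref{sec:main} constructs the protocol, and Section~\ref{sec:lower}
proves the lower bound. The appendix treats three agents with connected
pieces.

\subsection{Technical overview}

\paragraph{What additivity provides.}
Additive protocols allocate part of the cake without envy and then work on
what is left. This uses two facts: a union of envy-free allocations is
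envy-free, and a leftover piece is harmless once its value is below an
agent's advantage. Both fail for monotone valuations. A few slivers may
together be worth more than everything allocated so far. Lipschitz continuity
rules this out only when their length is of order $\eps$, and shrinking them
that far by repeated halving adds cuts at every halving.

\paragraph{Tracks and a remainder.}
We arrange the cake into $n-1$ ordered \emph{tracks}. A prefix of each track
forms one share, and everything else forms the last share, the
\emph{remainder}. The prefixes can be grown together so that, at every
moment, any $n-1$ of the agents can divide them without envy. Initially the
remainder is the whole cake. If it eventually ceases to be envied, we stop
when the last agent who wants it becomes indifferent, and give it to her.
Whenever a track runs out, we extend it by another interval. Once all the
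cake has been placed, the remainder lies within $n-1$ such intervals. We have
no control over which ones.

\paragraph{Treasures: outbidding every possible remainder.}
The main new step makes this lack of control irrelevant. We partition the
cake into $n^{O(1)}$ blocks and find, for each agent, several disjoint
\emph{treasures}. A treasure is a union of fewer than $n$ intervals that she
values, up to a negligible error, at least as much as \emph{every} union of
$n-1$ blocks. We place treasures on the tracks first. Each agent then sees a
share that contains one of her treasures, so she cannot prefer the final
remainder by more than that error.

To find the treasures, we repeatedly select each agent's best union of blocks
and refine the partition there, while coarsening it elsewhere. A
multiplicative-weights argument shows that no location is selected too often.
Many rounds therefore have disjoint selections. The agents take the best of
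these as treasures, and a round that nobody takes supplies the partition.

\paragraph{A search without nesting.}
Locating the stopping point by nested bisection would multiply logarithms. We
instead keep a finite set of candidates for all $n-1$ prefix lengths and
query its coordinatewise median. Since $n$ and $n-1$ are coprime, the agents'
demands satisfy a strict counting inequality. This excludes a fraction
$1/(2n^2)$ of the candidates at each step.

\subsection{Related work}

\paragraph{Extra cuts for additive valuations.}
Barbanel and Brams~\cite{BB} and Saberi and Wang~\cite{SW} gave moving-knife
procedures with extra cuts for four and five agents. Aziz and
Mackenzie~\cite{AM} gave a bounded discrete protocol for every $n$. The query
bound has since become singly exponential~\cite{YB}, polynomial in
expectation~\cite{MSrand}, and polynomial in the worst case~\cite{Aziz}.
Such exact bounds do not extend to monotone valuations. If two agents share
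the valuation $\max\{\mu_1,\mu_2\}$, for probability measures $\mu_1,\mu_2$,
then a split is $\eps$-envy-free precisely when it is $\eps$-equitable for
$\mu_1,\mu_2$. Procaccia and Wang~\cite{PW} showed that finding such a split
takes $\Omega(\log(1/\eps)/\log\log(1/\eps))$ Robertson--Webb queries.

\paragraph{Nonadditive valuations.}
The envy-cycle method of Lipton, Markakis, Mossel and Saberi~\cite{LMMS}
handles any number of monotone agents. Applied to a grid, it uses a number of
queries and cuts that is linear in $1/\eps$. Without monotonicity, connected
division is hard for four agents~\cite{HR} and even for three~\cite{HMR}. Our
preprocessing, which rounds, tilts and interpolates the valuations so that
the desired point is rational, follows Hollender and Rubinstein~\cite{HR} and
Mackenzie and Suzuki~\cite[Appendix~B]{MS}.

\paragraph{Matching and median search.}
Meunier and Su~\cite{MeunierSu} proved that a cake can be cut into $n-1$
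pieces that can be assigned without envy whichever agent leaves. Our balanced
positions are a version of these divisions for separate tracks. We compare
them by the counting argument familiar from assignment markets~\cite{DG}.
Eliminating candidates by querying a central point is the method of Chen, Li
and Yannakakis for contraction maps~\cite{CLY}. Aziz~\cite{Aziz} uses
coordinatewise medians over candidate assignments to compute envy-free trims.
Our search works with candidate positions and makes no cut queries.

\paragraph{Packing and piercing.}
For families of unions of $d$ intervals, Tardos~\cite{Tardos} and
Kaiser~\cite{Kaiser} bounded the piercing number in terms of the packing
number. Our treasure lemma is an algorithmic counterpart of this duality. It
combines the endpoint count in Alon's proof~\cite{Alon} with reweighting in
the style of Br\"onnimann and Goodrich~\cite{BG}.

\section{Model and preliminaries}\label{sec:model}

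\subsection{Valuations and allocations}
A \emph{piece} is a finite union of intervals of $[0,1]$. We identify pieces
that differ in finitely many points, and write $|S|$ for the length of $S$.
Each of $n\ge2$ agents has a real-valued valuation $v_i$ on pieces, with
$v_i(\varnothing)=0$. It is \emph{monotone and $L$-Lipschitz} if
\[
 0\le v_i(S')-v_i(S)\le L\,|S'\setminus S|
 \qquad\text{whenever }S\subseteq S'.
\]
We assume nothing else. In particular, the class contains all additive
valuations with densities at most $L$. The bound $L$ is known, and
$0<\eps\le L$.

A \emph{complete allocation} is a partition of the cake into pieces
$A_1,\ldots,A_n$. Its \emph{cuts} are the points of $(0,1)$ at which the owner
changes. It is \emph{$\eps$-envy-free} if $v_i(A_i)\ge v_i(A_j)-\eps$ for all
$i,j$.

\subsection{Queries and computation}
A \emph{value query} names an agent $i$ and a piece $S$, and returns $v_i(S)$.
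Query complexity counts only these calls. In the computational model, as
in~\cite{HR,MS}, the input consists of valuation descriptions and the
rationals $L$ and $\eps$ in binary. A fixed polynomial-time algorithm returns
the rational value $v_i(S)$ from the description of $v_i$ and the rational
endpoints of $S$.

\subsection{Passing to a grid}
Divide the cake into $N=\lceil5nL/\eps\rceil$ \emph{cells} of equal length. For
a set $S$ consisting of $\#S$ cells, put
\[
 w_i(S)=N\lfloor Nv_i(S)/L\rfloor+\#S,\qquad D=N+1.
\]
One value query determines $w_i(S)$. Note that $N\ge5n$.

\begin{lemma}\label{lem:grid}
The function $w_i$ is integer-valued, $w_i(\varnothing)=0$, and adding a cell
increases it by at least $1$ and at most $D$. An allocation of the cells whose
envy under the $w_i$ is at most $2nD$ is $\eps$-envy-free under the $v_i$.
\end{lemma}
\begin{proof}
Adding a cell increases $Nv_i/L$ by an amount in $[0,1]$, so it increases the
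floor by $0$ or $1$. This gives the first assertion. Also
$|Lw_i(S)/N^2-v_i(S)|\le L/N$. Envy under the $v_i$ is therefore at most
$2nDL/N^2+2L/N\le(4n+2)L/N\le\eps$.
\end{proof}

\section{Any number of agents}\label{sec:main}

\begin{theorem}\label{thm:main}
For $n\ge2$ agents with monotone $L$-Lipschitz valuations and every
$0<\eps\le L$, a deterministic protocol finds a complete $\eps$-envy-free
allocation with $O(n^2\log n)$ cuts using $n^{O(n)}\log(2L/\eps)$ value
queries. Every queried piece has $O(n^2\log n)$ intervals. All implied
constants are absolute.
\end{theorem}

\begin{theorem}\label{thm:time}
For every fixed $n$, such an allocation can be computed from valuation
descriptions in time polynomial in the input length.
\end{theorem}

Sections~\ref{sec:balanced} and~\ref{sec:search} describe how to grow shares
along given tracks and how to search among them. Sections~\ref{sec:treasure}
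and~\ref{sec:tracks} choose the tracks. Sections~\ref{sec:protocol}
and~\ref{sec:time} prove the two theorems. Throughout, we work with the
valuations $w_i$ and write
\[
 d=n-1,\qquad \rho=n/d=1+1/d.
\]

\subsection{Balanced positions}\label{sec:balanced}
A \emph{track} is a list of distinct cells, possibly empty. Fix tracks
$T_1,\ldots,T_d$ containing $c_1,\ldots,c_d$ cells, and let $T_j(a)$ be the set
of the first $a$ cells of $T_j$. Put $U_{ij}(a)=w_i(T_j(a))$ for integers
$0\le a\le c_j$. Interpolate linearly between consecutive integers, and
continue with slope one outside $[0,c_j]$. Each $U_{ij}:\R\to\R$ is then
continuous and strictly increasing, with $U_{ij}(0)=0$.

A \emph{position} is a vector $x\in\R^d$. Agent $i$'s \emph{favourites} at $x$
are the tracks attaining
\[
 u_i(x)=\max_jU_{ij}(x_j).
\]
An \emph{assignment} at $x$ distributes one unit of mass from each agent among
her favourites. The \emph{load} of a track is the mass it receives, so the
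loads sum to $n$. The position is \emph{balanced} if some assignment gives
every track load $\rho$.

\begin{lemma}\label{lem:count}
Let $x$ be balanced and let $A\subseteq[d]$ be nonempty.
\begin{enumerate}[label=(\alph*)]
\item At least $|A|+1$ agents have a favourite in $A$.
\item If $A\ne[d]$, at most $|A|$ agents have all their favourites in $A$.
\item Any $n-1$ agents can be matched to distinct favourites.
\end{enumerate}
\end{lemma}
\begin{proof}
The total load of $A$ is $|A|+|A|/d$. This exceeds $|A|$, which gives (a). It
is less than $|A|+1$ when $A\ne[d]$, which gives (b). After one agent is
removed, (a) implies Hall's condition for the tracks, proving (c).
\end{proof}

\begin{lemma}\label{lem:path}
For every $t\in\R$ there is exactly one balanced position $x(t)$ whose
coordinates sum to $t$. We have $x(0)=0$, and every coordinate of $x(t)$ is
continuous and strictly increasing in $t$.
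\end{lemma}
\begin{proof}
We first compare two balanced positions $x,x'$. Let $A=\{j:x'_j>x_j\}$. An
agent with a favourite in $A$ at $x$ has all her favourites in $A$ at $x'$. By
Lemma~\ref{lem:count}(a) and (b), $A$ is empty or equals $[d]$. Exchanging the
roles of $x$ and $x'$ shows that they are equal or that one exceeds the other
in every coordinate. This proves uniqueness and strict increase.

For existence, let $\Delta=\{x:\sum_jx_j=t,\ x_j\ge-B\text{ for all }j\}$.
Every $x\in\Delta$ has a coordinate that is at least $t/d$. For large $B$, a
track with $x_j=-B$ is therefore nobody's favourite. Let $\Lambda(x)$ be the
set of load vectors of assignments at $x$. This correspondence has nonempty
convex values and a closed graph. Apply Kakutani's theorem to
\[
 (x,\lambda)\longmapsto
 \Bigl(\operatorname*{arg\,min}_{x'\in\Delta}\langle\lambda,x'\rangle\Bigr)
 \times\Lambda(x)
\]
on $\Delta\times\{\lambda\ge0:\sum_j\lambda_j=n\}$. At a fixed point, every
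track with $x_j>-B$ has minimum load, and every other track has load zero. If
there were a track of the second kind, all loads would be zero. Hence there is
none, and all loads are equal.

The coordinates of $x(t)$ increase and sum to $t$, so they are $1$-Lipschitz.
At the position $0$, every track is a favourite of every agent, so $x(0)=0$.
\end{proof}

Let $K=\prod_j[0,c_j]$. The \emph{top position} $\bar x$ is the last point of
the path $x(t)$ in $K$. It has $\bar x_j=c_j$ for at least one $j$, and we call
such a track \emph{full}. By strict increase, $\bar x$ is the only balanced
position in $K$ with some coordinate equal to its upper bound.

\subsection{A search principle for balanced positions}\label{sec:search}
We need to compute the top position, and also the point of the path at which
a decreasing function vanishes. One search does both. Call an affine function
or inequality \emph{small} if its coefficients, including the constant term,
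are integers of magnitude $N^{O(1)}$.

\begin{definition}
A \emph{stopping function} is a continuous function $G:K\to\R$ such that
\begin{enumerate}[label=(\roman*)]
\item $G(x)>G(x')$ whenever $x\le x'$ coordinatewise and $x\ne x'$;
\item $K$ is covered by finitely many polytopes, defined by small
inequalities, on each of which $G$ is a small affine function;
\item $G$ can be evaluated at any point with $O(n^2)$ queries.
\end{enumerate}
\end{definition}

If $G(0)\ge0\ge G(\bar x)$, then by Lemma~\ref{lem:path} exactly one balanced
position in $K$ is a zero of $G$.

\begin{lemma}\label{lem:search}
The top position can be computed exactly with $O(n^6\log N)$ queries. So can
the balanced zero of a stopping function $G$ with $G(0)\ge0\ge G(\bar x)$.
\end{lemma}
\begin{proof}
Write $x^*$ for the desired position. We place it in a finite set of
candidates, describe a test, and show that every unsuccessful test discards
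many candidates.

\smallskip
\noindent\emph{Candidates.}
Choose a polytope in $K$ that contains $x^*$, is defined by small inequalities,
and on which all $U_{ij}$, and $G$ if present, are small affine functions. Add
the inequalities saying that every favourite at $x^*$ remains a favourite.
Finally add the equation $G=0$ or, for the top position, $x_j=c_j$ for a full
track $j$. Every point of the resulting polytope is balanced, so by uniqueness
this polytope is $\{x^*\}$. Thus $x^*$ solves $d$ independent small equations.
By Cramer's rule, its coordinates are rational with denominators at most a
known bound $Q=N^{O(n)}$.

The initial candidates are all tuples $(a_1/b_1,\ldots,a_d/b_d)\in K$ with
integers $a_j$ and $1\le b_j\le Q$. Different representations of one point
count separately. There are $N^{O(n^2)}$ candidates.

\smallskip
\noindent\emph{The test.}
Let $z$ be a coordinatewise median of the remaining candidates. Thus, for each
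$j$, at most half have $x_j>z_j$ and at most half have $x_j<z_j$. Compute all
$U_{ij}(z_j)$, and $G(z)$ if present, with $O(n^2)$ queries.

Suppose first that $z$ is balanced. By Lemma~\ref{lem:path}, either $z=x^*$ or
one of them exceeds the other in every coordinate. The sign of $G(z)$ tells us
which case holds. For the top position, $z=x^*$ if some $z_j=c_j$, and $z$ is
below $x^*$ otherwise. We either stop or discard at least half of the
candidates by their first coordinate.

Now suppose that $z$ is not balanced. Choose an assignment at $z$ whose load
vector $\lambda$ minimises $\sum_j\lambda_j^2$, and put
$J=\{j:\lambda_j>\rho\}$. This is a nonempty proper subset of $[d]$. An agent
who sends mass to $J$ has all her favourites in $J$, since otherwise she could
move some mass to a less loaded track. For a candidate $x$, define
\[
 A(x)=\{j\in J:x_j\ge z_j\}\cup\{j\notin J:x_j>z_j\},
 \qquad s(x)=\sum_{j\in A(x)}(\lambda_j-\rho).
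\]

Let $A=A(x^*)$, and suppose that agent $i$ sends mass to some $j\in A$. For
every $l\notin A$,
\[
 U_{il}(x^*_l)\le U_{il}(z_l)\le U_{ij}(z_j)\le U_{ij}(x^*_j).
\]
Equality in the first step requires $l\notin J$, and equality in the last
requires $j\in J$. In that case the middle step is strict. Hence all her
favourites at $x^*$ lie in $A$. If $A$ is nonempty and proper,
Lemma~\ref{lem:count}(b) gives $\sum_{j\in A}\lambda_j\le|A|$, and so
$s(x^*)\le-1/d$. We therefore discard every candidate with
\[
 \varnothing\ne A(x)\ne[d]\qquad\text{and}\qquad s(x)>-1/d.
\]

We can also exclude one of the two cases $A(x^*)=[d]$ and
$A(x^*)=\varnothing$. For a stopping function, $x^*\ne z$, so the first case
implies $G(z)>0$ and the second implies $G(z)<0$. For the top position, the
first is impossible if $z_l=c_l$ for some $l\notin J$. If there is no such $l$,
the second is impossible, because it would give $x^*_j<c_j$ for all $j$. We
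discard all candidates in the excluded case.

\smallskip
\noindent\emph{Progress.}
Draw $x$ uniformly from the candidates present before the test, and let
$p_j=\Pr[j\in A(x)]$. The median property gives $p_j\ge1/2$ for $j\in J$ and
$p_j\le1/2$ for $j\notin J$. Since $\sum_j(\lambda_j-\rho)=0$,
\[
 \mathbb E[s(x)]=\sum_j(\lambda_j-\rho)(p_j-\tfrac12)\ge0.
\]
Let $\alpha$ be the fraction discarded, and $\beta$ the fraction that survive
with $A(x)$ nonempty and proper. We always have $s(x)\le n$, and $s(x)=0$ when
$A(x)$ is $\varnothing$ or $[d]$. Consequently $0\le n\alpha-\beta/d$.

All other survivors have the same set $A(x)$, either $\varnothing$ or $[d]$.
They form at most half of the candidates, by the bounds on $p_j$ and because
$J$ and its complement are nonempty. Therefore
\[
 \tfrac12\le\alpha+\beta\le(1+nd)\alpha\le n^2\alpha.
\]
Every unsuccessful test thus discards a fraction at least $1/(2n^2)$, and
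$x^*$ is never discarded. The search ends within $O(n^4\log N)$ tests.
\end{proof}

\subsection{Blocks and treasures}\label{sec:treasure}
The next lemma is the reason that the number of cuts does not depend on
$\eps$. Its construction takes logarithmically many rounds, but its output
retains only boundedly many intervals from them. An \emph{interval} now means
a set of consecutive cells.

\begin{lemma}\label{lem:treasure}
With $n^{O(n)}\log N$ queries, each on at most $d$ intervals, one can find a
partition of the cells into $O(n^6)$ intervals, called \emph{blocks}, and $d$
sets of cells for each agent, called her \emph{treasures}, such that:
\begin{enumerate}[label=(\alph*)]
\item the $nd$ treasures are pairwise disjoint, and each is a union of at most
$d$ intervals;
\item if $P$ is a treasure of agent $i$ and $S$ is contained in a union of at
most $d$ blocks, then $w_i(S)\le w_i(P)+dD$.
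\end{enumerate}
\end{lemma}
\begin{proof}
Put $m=5n^6$ and $T=m\lceil\log_2N\rceil$. Give every cell weight one. In each
round $t=1,\ldots,T$, let $W$ be the current total weight and do the following.
\begin{enumerate}[label=(\arabic*)]
\item Partition the cells into blocks. Each cell of weight greater than $W/m$
is a \emph{heavy} block on its own. Group the other cells greedily, from left
to right, into maximal intervals of weight at most $W/m$, called \emph{light}
blocks.
\item For each agent $i$, find by exhaustive search a union $P_i^t$ of at most
$d$ light blocks that maximises $w_i$. The empty union is allowed.
\item Double the weight of every cell in $E_t=\bigcup_iP_i^t$.
\end{enumerate}
Any two consecutive blocks together weigh more than $W/m$, so a round has at
most $2m$ blocks. The total number of queries is at most
$Tn(2m+1)^d=n^{O(n)}\log N$.

We next show that $n^2$ of the sets $E_t$ are pairwise disjoint. Each is a
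union of at most $n^2$ light blocks, so the final total weight is at most
$N(1+n^2/m)^T$. A cell that lies in $k$ of the sets has final weight $2^k$.
Hence
\[
 k\le\log_2N+\tfrac32n^2T/m\le2n^2T/m.
\]
If $E_s$ and $E_t$ meet, then one of them contains the first cell of one of the
other's blocks. The graph of intersecting pairs of rounds therefore has at most
$T\cdot n^2\cdot2n^2T/m$ edges, and average degree at most $4n^4T/m$. By
Tur\'an's bound, which the minimum-degree greedy algorithm attains, it has an
independent set of size at least
\[
 \frac{T}{1+4n^4T/m}\ge\frac{m}{5n^4}=n^2.
\]

Keep $n^2$ such rounds. Each agent $i$ in turn takes, among the rounds not yet
taken, the $d$ with the largest values $w_i(P_i^t)$. The corresponding sets
$P_i^t$ are her treasures. They lie in distinct disjoint sets $E_t$, which
proves (a).

Since $nd<n^2$, some kept round $r$ is not taken. Output its partition. Every
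treasure $P$ of agent $i$ satisfies $w_i(P)\ge w_i(P_i^r)$. In a union of at
most $d$ blocks of round $r$, the light blocks are together worth at most
$w_i(P_i^r)$. The heavy blocks are single cells, and they add at most $dD$ by
Lemma~\ref{lem:grid}. Monotonicity gives (b).
\end{proof}

\subsection{Building the tracks}\label{sec:tracks}
For disjoint tracks and an integer position $a\in K$, the \emph{remainder}
$R(a)$ is the set of cells outside $T_1(a_1),\ldots,T_d(a_d)$. Floors of
vectors are taken coordinatewise.

\begin{lemma}\label{lem:tracks}
With $n^{O(n)}\log N$ queries, one can partition the cells into $d$ tracks
such that:
\begin{enumerate}[label=(\alph*)]
\item their top position satisfies
$w_i(R(\lfloor\bar x\rfloor))\le u_i(\bar x)+dD$ for every agent $i$;
\item for every integer position $a\in K$, the partition
$T_1(a_1),\ldots,T_d(a_d),R(a)$ has $O(n^2\log n)$ cuts.
\end{enumerate}
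Every queried piece has $O(n^2\log n)$ intervals.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:treasure}, and subdivide the blocks at all endpoints of
treasures. This gives $O(n^6)$ intervals, called \emph{fragments}.

Start with empty tracks. Each step computes the top position by
Lemma~\ref{lem:search}, selects a full track, and appends at most one fragment
to it. The old top position remains balanced and remains in the box, so the
top position never decreases. Two consequences hold from then on. All cells of
a track that was full at some step remain within its first
$\lfloor\bar x_j\rfloor$ cells. In particular, the cells beyond this prefix all
belong to the track's last fragment.

To decide which fragment to append, each track keeps a \emph{queue} of
unplaced fragments in left-to-right order. The queues are initially empty. We
fill them in two stages.

\smallskip
\noindent\emph{Stage 1: treasures.}
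All agents start \emph{unserved}. If the selected track has a nonempty queue,
append the first fragment of that queue. Otherwise, declare \emph{served} the
owner of the treasure most recently issued to this track, if there is one. The
stage ends if everyone is now served. If not, choose an unserved agent with the
fewest treasures issued so far, and issue a new treasure of hers as the track's
queue.

Consider a moment at which a treasure is about to be issued and $h$ agents are
unserved. Each earlier treasure of an unserved agent is the latest treasure
issued to one of the other $d-1$ tracks. The chosen agent has therefore had at
most $(d-1)/h$ treasures issued, and an unused one is available. It also
follows that the agent who is served $h$th from last has at most $n/h+1$
treasures issued in total. The stage thus issues $O(n\log n)$ treasures. It
terminates because every step but the last places a fragment or issues a
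treasure.

When agent $i$ becomes served, a full track contains the whole of one of her
treasures, say $P_i$. Hence
\begin{equation}\label{eq:served}
 u_i(\bar x)\ge w_i(P_i)
\end{equation}
for the rest of the construction.

\smallskip
\noindent\emph{Stage 2: the rest of the cake.}
Empty all queues, and continue until every fragment is placed. If the selected
track has an empty queue, first \emph{redistribute}: list all $f$ unplaced
fragments from left to right, and split this list into $d$ consecutive queues
of sizes $\lfloor f/d\rfloor$ or $\lceil f/d\rceil$. These replace the old
queues, with a longest one going to the selected track. In either case, append
the first fragment of the selected track's queue.

Before the next redistribution, at least one fragment is placed and some
queue is exhausted. The number of unplaced fragments therefore falls by at
least $\max\{1,\lfloor f/d\rfloor\}\ge f/(2d)$. There are $O(n\log n)$
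redistributions.

\smallskip
\noindent\emph{The two conclusions.}
At the end, $R(\lfloor\bar x\rfloor)$ is contained in the last fragments of the
$d$ tracks, and hence in at most $d$ blocks. Lemma~\ref{lem:treasure}(b) and
\eqref{eq:served} give (a).

For (b), call the set of cells appended from one queue a \emph{batch}. A batch
occupies consecutive places in its track, in left-to-right order. A batch from
Stage~1 is an initial part of a treasure, so it has at most $2d$ endpoints.
There are $O(n\log n)$ such batches. A batch from Stage~2 is an interval minus
the batches completed before its queue was formed, so it has at most two new
endpoints. There are $O(n^2\log n)$ such batches. All batches together thus
have $O(n^2\log n)$ endpoints. A prefix of a track consists of whole batches
and an initial part of one more, and adds at most one endpoint. This proves
(b), and also bounds the number of intervals in each query.

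The two stages take $O(n^6)$ steps, each costing $O(n^6\log N)$ queries.
Together with Lemma~\ref{lem:treasure}, this gives the query bound.
\end{proof}

\subsection{The protocol and its query bound}\label{sec:protocol}
It remains to stop the growth of the shares at the right moment.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Construct the tracks of Lemma~\ref{lem:tracks}. For $x\in K$, interpolate the
value of the remainder and compare it with the other shares by putting
\[
 H_i(x)=\int_0^1w_i\bigl(R(\lfloor x+\tau\mathbf1\rfloor)\bigr)\,
 \mathrm d\tau,\qquad
 G(x)=\max_i\bigl(H_i(x)-u_i(x)\bigr)-dD.
\]

We check that $G$ is a stopping function. Each $H_i$ is continuous. Increasing
a coordinate of $x$ removes a cell from the remainder for a set of $\tau$ of
positive measure, so $H_i$ is strictly decreasing. Since $u_i$ is continuous
and nondecreasing, $G$ is continuous and satisfies~(i).

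Fix a unit cube of the integer grid and an order of the coordinates' offsets
within it. On the resulting closed simplex, every $H_i$ and $U_{ij}$ is affine,
with integer coefficients of magnitude $O(nN^2)$. Fixing a favourite for each
agent and a maximiser in $G$ adds small inequalities, and gives~(ii). Finally,
the integrand involves at most $n$ different remainders, which gives~(iii).

If $G(0)\le0$, every agent values the whole cake at most $dD$ under $w_i$, and
we give it to any one agent. Otherwise, observe that
$H_i(\bar x)\le w_i(R(\lfloor\bar x\rfloor))$, so $G(\bar x)\le0$ by
Lemma~\ref{lem:tracks}(a). Lemma~\ref{lem:search} finds a balanced position
$x^*$ with $G(x^*)=0$. Thus
\[
 H_i(x^*)\le u_i(x^*)+dD\qquad\text{for all }i,
\]
with equality for some agent $i^*$. Put $a=\lfloor x^*\rfloor$. Give $R(a)$ to
$i^*$. By Lemma~\ref{lem:count}(c), match the other agents to distinct
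favourites at $x^*$, and give $T_j(a_j)$ to the agent matched to track $j$.

Every agent $i$ values each $T_j(a_j)$ at most $u_i(x^*)$. Agent $i^*$ values
the remainder at least $H_{i^*}(x^*)\ge u_{i^*}(x^*)$, so she has no envy. Any
other agent $i$ values her own share at least $u_i(x^*)-D$. She values the
remainder at most $H_i(x^*)+dD\le u_i(x^*)+2dD$. Her envy is therefore at most
$(2d+1)D\le2nD$.

The allocation is $\eps$-envy-free by Lemma~\ref{lem:grid}.
Lemma~\ref{lem:tracks}(b) bounds its cuts and the number of intervals in the
final queries. The total number of queries is
$n^{O(n)}\log N=n^{O(n)}\log(2L/\eps)$.
\end{proof}

\subsection{Computation from valuation descriptions}\label{sec:time}
The grid and the candidate set are exponentially large in the input length,
so neither can be listed. Both have short implicit descriptions.

\begin{proof}[Proof of Theorem~\ref{thm:time}]
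Fix $n$. In Lemma~\ref{lem:treasure}, the weights have $O(\log N)$ bits and are
constant on each of $O(\log N)$ intervals. The blocks of a round can therefore
be found by binary search on cumulative weight. The intersection graph has
$O(\log N)$ vertices. Tracks and queues are lists of constantly many intervals.

In Lemma~\ref{lem:search}, the assignment at $z$ depends only on the sets of
favourites, so computing it takes constant time. It remains to find the
medians. Whether a candidate survives a test depends only on the signs of
$x_j-z_j$. After $r$ tests, the tested coordinates divide $K$ into at most
$(2r+1)^d$ products of points and intervals. Each product survives or is
discarded as a whole.

The number of candidates in such a product is a product of one-dimensional
counts. Each is the number of integer pairs $(a,b)$ with $1\le b\le Q$ and
$a/b$ in a given rational interval. Such counts reduce to sums
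$\sum_{b\le Q}\lfloor tb\rfloor$ with $t$ rational, which the Euclidean
algorithm evaluates in polynomial time. We can therefore count the survivors
with $x_j\le t$ for any rational $t$. Bisection confines the lower median to an
interval shorter than $1/Q^2$, and continued fractions recover it as the only
rational there with denominator at most $Q$.

Thus all test points have $O(\log N)$ bits. The protocol evaluates the
valuations $O(\log N)$ times, on pieces with constantly many endpoints in
$\frac1N\mathbb Z$, and all other work is polynomial in the input length.
\end{proof}

\section{A matching query lower bound}\label{sec:lower}
A standard search adversary shows that the logarithm is necessary.

\begin{theorem}\label{thm:lower}
Let $n\ge2$, $q\ge1$ and $\eps\le L/2$. Consider a deterministic value-query
protocol that finds a complete $\eps$-envy-free allocation for all monotone
$L$-Lipschitz valuations. If each queried piece has at most $q$ endpoints and
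the output has at most $q$ cuts, then on some input the protocol makes at least
$\log_2\bigl(\lfloor L/(2\eps)\rfloor/(2q)\bigr)$ queries.
\end{theorem}
\begin{proof}
Take $M=\lfloor L/(2\eps)\rfloor$ disjoint intervals of length $2\eps/L$. All
agents have the valuation $v(S)=L\,|S\cap I|$ for one unknown interval $I$
among them. An $\eps$-envy-free allocation must cut the interior of $I$, since
a sole owner of $I$ is envied by $2\eps$.

On a query $S$, the adversary drops the at most $q$ remaining intervals whose
interiors contain an endpoint of $S$. Every other interval lies inside or
outside $S$, and the adversary answers according to the larger group. After $t$
queries, at least $(M+q)/2^t-q$ intervals are consistent with all answers. The
output must cut each of them, so this number is at most $q$ when the protocol
stops. Hence $2^t\ge M/(2q)$.
\end{proof}

\appendix
\section{Three agents with connected pieces}
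With only two tracks, the shares can grow from opposite ends of the cake. The
remainder is then an interval, and no treasures are needed.

\begin{proposition}\label{prop:three}
For three agents with monotone $L$-Lipschitz valuations, a complete connected
$\eps$-envy-free allocation can be found with $O(\log(2L/\eps))$ value queries
on intervals.
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:count}, \ref{lem:path} and~\ref{lem:search} do not require
disjoint tracks. Let $T_1$ list all cells from left to right, and $T_2$ from
right to left. The top position is $(N,N)$. For integers $0\le a,b\le N$, let
$h_i(a,b)$ be the $w_i$-value of cells $a+1,\ldots,N-b$ when $a+b\le N$, and
$N-a-b$ otherwise. This is strictly decreasing in both arguments. Put
\[
 H_i(x)=\int_0^1h_i(\lfloor x+\tau\mathbf1\rfloor)\,\mathrm d\tau,\qquad
 G(x)=\max_i\bigl(H_i(x)-u_i(x)\bigr).
\]
As in Section~\ref{sec:protocol}, $G$ is a stopping function, and
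$G(0)>0>G(N,N)$. Compute its balanced zero $x^*$. Some agent has
$H_i(x^*)=u_i(x^*)\ge0$, which forces
$\lfloor x^*_1\rfloor+\lfloor x^*_2\rfloor\le N$. Give her the middle interval
determined by $\lfloor x^*\rfloor$, and assign the two end intervals by
Lemma~\ref{lem:count}(c). Rounding lowers the value of each end interval by at
most $D$ and raises that of the middle one by at most $2D$. The envy is at
most $3D$, so Lemma~\ref{lem:grid} applies.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Alon} N.~Alon. Piercing $d$-intervals. \emph{Discrete \&
Computational Geometry}, 19, 1998.
\bibitem{Aziz} H.~Aziz. A deterministic polynomial-query protocol for
envy-free cake cutting. arXiv:2611.30002, 2026.
\bibitem{AM} H.~Aziz and S.~Mackenzie. A discrete and bounded envy-free cake
cutting protocol for any number of agents. \emph{FOCS}, 2016.
\bibitem{BB} J.~B.~Barbanel and S.~J.~Brams. Cake division with minimal cuts:
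envy-free procedures for three persons, four persons, and beyond.
\emph{Mathematical Social Sciences}, 48, 2004.
\bibitem{BG} H.~Br\"onnimann and M.~T.~Goodrich. Almost optimal set covers in
finite VC-dimension. \emph{Discrete \& Computational Geometry}, 14, 1995.
\bibitem{CLY} X.~Chen, Y.~Li and M.~Yannakakis. Computing a fixed point of
contraction maps in polynomial queries. \emph{STOC}, 2024.
\bibitem{DG} G.~Demange and D.~Gale. The strategy structure of two-sided
matching markets. \emph{Econometrica}, 53, 1985.
\bibitem{DQS} X.~Deng, Q.~Qi and A.~Saberi. Algorithmic solutions for
envy-free cake cutting. \emph{Operations Research}, 60, 2012.
\bibitem{FHLT} A.~Filos-Ratsikas, A.~Hollender, M.~Latifian and G.~Tyrovolas.
Envy-free cake-cutting for five agents. arXiv:2611.33149, 2026.
\bibitem{GRRS} R.~Gao, M.~Roghani, A.~Rubinstein and A.~Saberi. Hardness of
approximate Sperner and applications to envy-free cake cutting. \emph{FOCS},
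2024.
\bibitem{HMR} A.~Hollender, G.~Maystre and K.~Risse. On cutting cakes and
crossing curves. arXiv:2606.13980, 2026.
\bibitem{HR} A.~Hollender and A.~Rubinstein. Envy-free cake-cutting for four
agents. \emph{Journal of the ACM}, 2025.
\bibitem{Kaiser} T.~Kaiser. Transversals of $d$-intervals. \emph{Discrete \&
Computational Geometry}, 18, 1997.
\bibitem{LMMS} R.~J.~Lipton, E.~Markakis, E.~Mossel and A.~Saberi. On
approximately fair allocations of indivisible goods. \emph{EC}, 2004.
\bibitem{MSrand} S.~Mackenzie and M.~Suzuki. Exact envy-free cake cutting with
polynomial expected queries. arXiv:2610.28535, 2026.
\bibitem{MS} S.~Mackenzie and M.~Suzuki. Nearly settling the complexity of
connected $\eps$-envy-free cake cutting. arXiv:2611.20890, 2026.
\bibitem{MeunierSu} F.~Meunier and F.~E.~Su. Multilabeled versions of
Sperner's and Fan's lemmas and applications. \emph{SIAM Journal on Applied
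Algebra and Geometry}, 3, 2019.
\bibitem{PW} A.~D.~Procaccia and J.~Wang. A lower bound for equitable cake
cutting. \emph{EC}, 2017.
\bibitem{SW} A.~Saberi and Y.~Wang. Cutting a cake for five people.
\emph{AAIM}, 2009.
\bibitem{Stromquist} W.~Stromquist. How to cut a cake fairly. \emph{American
Mathematical Monthly}, 87, 1980.
\bibitem{Su} F.~E.~Su. Rental harmony: Sperner's lemma in fair division.
\emph{American Mathematical Monthly}, 106, 1999.
\bibitem{Tardos} G.~Tardos. Transversals of 2-intervals, a topological
approach. \emph{Combinatorica}, 15, 1995.
\bibitem{YB} Q.~Ye and Y.~Bai. Cutting down the tower: single-exponential
envy-free cake cutting. arXiv:2609.05191, 2026.
\end{thebibliography}
\end{document}
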